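\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Super-Ramanujan graphs beyond the Tracy--Widom scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How far below $2\sqrt{d-1}$ can the second eigenvalue of a $d$-regular graph on $n$ vertices be? For fixed $d$, random graphs and the recent theorem of Cohen and Maor both give a margin of order $n^{-2/3}$, the Tracy--Widom scale. We prove that this scale is not extremal. For every $d\ge3$, every $\delta>0$ and every large even $n$, there is a simple $d$-regular bipartite graph on $n$ vertices whose nontrivial eigenvalues are at most $2\sqrt{d-1}-n^{-2/5-\delta}$ in absolute value. A deterministic algorithm finds it in polynomial time.

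The proof builds on the determinant weight of Jadbabaie, Saberi and Sra (2026). We increase a regularized determinant by switching pairs of edges. If the search stopped with a small margin, optimality under switches would make the resolvent almost nonnegative, and hence small in mean square. Optimality in the regularizing variables would make it large.
\end{abstract}

\section{Introduction}

A connected $d$-regular graph is Ramanujan if its eigenvalues other than $\pm d$ have absolute value at most $2\sqrt{d-1}$. The Alon--Boppana theorem~\cite{Nilli} makes this threshold optimal as the number $n$ of vertices tends to infinity. It does not determine the optimum at a given size. Call $2\sqrt{d-1}-\lambda_2$ the \emph{margin} of the graph. For fixed $d$, the margin is at most $O(1/\log^2n)$, by Friedman~\cite{Fr93}. We ask how large it can be made.

The first Ramanujan families were arithmetic~\cite{LPS,Margulis}. Marcus, Spielman and Srivastava obtained bipartite Ramanujan graphs of all degrees~\cite{MSS1} and multigraphs of all sizes~\cite{MSS4}. M.~B.~Cohen~\cite{Cohen} made the latter construction algorithmic, and a deterministic nonbipartite construction appears in~\cite{OpenAI}. Huang, McKenzie and Yau~\cite{HMY} proved that the extreme eigenvalues of a random regular graph have Tracy--Widom fluctuations on the scale $n^{-2/3}$. This gives margin $Cn^{-2/3}$ for any constant $C$ and all large $n$.

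G.~Cohen and Maor~\cite{CM} study graphs with positive margin, called \emph{super-Ramanujan}, and ask how small the spectral expansion can be in terms of $n$ and $d$. They obtain margin $\sqrt d/(4n^{2/3})$ for every $d\ge3$ and every even $n$. To our knowledge, no exponent below $2/3$ was known for any fixed degree. Our main result shows that extremal graphs beat the random-graph scale by a power of $n$.

\begin{theorem}[Super-Ramanujan graphs]\label{thm:main}
Fix $d\ge3$ and $\delta>0$. For every sufficiently large even $n$, there is a simple connected $d$-regular bipartite graph on $n$ vertices whose eigenvalues other than $\pm d$ satisfy
\[
 |\lambda|\le2\sqrt{d-1}-n^{-2/5-\delta}.
\]
A deterministic algorithm constructs such a graph in time polynomial in $n$. The girth of its output tends to infinity with $n$.
\end{theorem}

The Kesten--McKay law predicts a bounded number of eigenvalues within $n^{-2/3}$ of the threshold. In the interval that Theorem~\ref{thm:main} leaves empty, it predicts about $n^{2/5-3\delta/2}$. We do not determine the exact order of the largest margin.

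Our starting point is an idea of Jadbabaie, Saberi and Sra~\cite{JSS}. To sign a prescribed graph, they weight each partial signing by the determinant of its spectral constraint matrix, and give weight zero when that matrix is not positive definite. A local move multiplies the weight by an expression in a few entries of the inverse, and the same expression decides whether the move is feasible. Xu~\cite{Xu} derandomized their procedure on bipartite graphs, and Beiruty~\cite{Beiruty} analyzed a partial signing of maximal score. We apply the weight to the choice of the graph itself. Our move is the switch of two edges, a standard tool for random regular graphs (see~\cite{HMY}). From the rounding algorithm of~\cite{JSS} we also borrow the use of auxiliary variables in a potential and of paired steps that exploit its curvature.

Averaging over the available moves leads to the Ramanujan threshold. The additional margin comes from the fact that \emph{no single} switch helps at a local maximum. Suppose the margin there is about $\eps$. The individual switch inequalities then say, roughly, that entries of the resolvent are at least $-\eps$. Each row of the resolvent is an approximate eigenfunction with eigenvalue $2\sqrt{d-1}$. We show that for such a function a one-sided bound implies an $L^p$ bound for every $p<2$. The mean square entry is therefore at most $\eps^{p}$. A convex term in the potential forces the same mean square to be at least about $1/(n\sqrt\eps)$. These bounds conflict when $\eps\le n^{-2/5-\delta}$.

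\subsection{Contributions}
\begin{itemize}
\item \textbf{Main result: the exponent $2/5$.} Theorem~\ref{thm:main} improves the margin from order $n^{-2/3}$ to $n^{-2/5-\delta}$, in every fixed degree and at every large even size.
\item \textbf{Local maxima suffice.} Theorem~\ref{thm:stable} proves the bound at every approximate local maximum of the potential whose value is at least that of a Ramanujan starting graph.
\item \textbf{A moment bound from one-sided information.} Lemma~\ref{lem:moment} bounds resolvent entries deterministically. It uses no local law or eigenvector delocalization.
\end{itemize}
Section~\ref{sec:prelim} collects the identities we need. Section~\ref{sec:proof} analyzes local maxima, and Section~\ref{sec:complexity} shows how to find one.

\section{Mathematical preliminaries}\label{sec:prelim}

Fix a vertex set $V=V_1\sqcup V_2$ with $|V_1|=|V_2|=n/2$. A \emph{graph} is a $d$-regular bipartite multigraph with these sides. Its adjacency matrix is $A$, and $P=A/d$. Let $H$ be the space of vectors that sum to zero on each side, and let $\Pi$ be the orthogonal projection onto $H$. The nontrivial eigenvalues are those of $A$ on $H$. They are symmetric about zero.

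We write $\av\cdot$ for the average over vertices or over edges, $\one_v$ for a coordinate vector, and $x^\pm=\max\{\pm x,0\}$. Inequalities between functions are pointwise. The letter $C$ and the constants implied by $\lesssim$ and $O(\cdot)$ depend only on $d$ and $\delta$. The notation $o(\cdot)$ refers to $n\to\infty$, uniformly over the states, vertices and edges under consideration.

Put
\[
 q=d-1,\quad \theta=q^{-1/2},\quad \rho=2\sqrt q,\quad \alpha=\frac\rho d<1,\quad
 g=\frac{\sqrt q}{q-1},\quad h=\theta g,\quad \gamma=d\theta g^2 .
\]
Direct calculation gives
\begin{equation}\label{eq:constants}
 \frac1g=\rho-d\theta,\quad \rho g=1+dh,\quad
 \sqrt{1+4g^2}=1+2h=d\theta g,\quad \alpha=\frac{2g}{1+2h},\quad \gamma\le3\sqrt2 .
\end{equation}
Let $W_k$ count the closed walks of length $k$ at a vertex of the $d$-regular tree, and set
\[
 T(x)=\log x-\sum_{k\ge1}\frac{W_k}{kx^k}\qquad(x\ge\rho).
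\]
The derivative $T'(x)=\sum_{k\ge0}W_kx^{-k-1}$ is the diagonal Green function of the tree. It is strictly decreasing, and $T'(\rho)=g$~\cite{Kesten}.

Two published results are used, both only to start the search. For every even $n$, a graph with all nontrivial eigenvalues in $[-\rho,\rho]$ exists and can be computed in deterministic polynomial time~\cite{MSS4,Cohen}. In any sequence of such graphs with $n\to\infty$, all but $o(n)$ of the balls of any fixed radius are trees~\cite{AGV}. Consequently their normalized spectral moments converge to the numbers $W_k$.

\subsection{The effect of a switch}
Let $M=D-A$, with $D$ diagonal, be positive definite on $H$. Write $\det_HM$ for the determinant of its compression to $H$. Let $G$ be the inverse of that compression, extended by zero on $H^\perp$. Each row of $G$ sums to zero on each side.

For a vertex $x$ and an edge $e=uv$, define
\[
 z_x=G_{xx}-g,\qquad \bar z=\av z,\qquad z_e=\tfrac12(z_u+z_v),\qquad s_e=h+\alpha z_e-G_{uv}.
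\]
We call $s_e$ the \emph{slack} of $e$. Of the two entries $G_{ux},G_{vx}$, let $F_e(x)$ be the one whose indices lie on opposite sides, and let $F'_e(x)$ be the other. Finally, put
\[
 Q(y)=\sqrt{1+(2g+y)^2}-(1+2h)-\alpha y,\qquad c_0=\frac1{2(d\theta g)^3}.
\]
By~\eqref{eq:constants}, $Q(y)=c_0y^2+O(|y|^3)$ near zero. Also $0<Q''\le1$.

A \emph{switch} replaces edges $e=uv$ and $e'=u'v'$, where $u,u'\in V_1$, by $uv'$ and $u'v$. If the edges share an endpoint, it changes nothing.

\begin{lemma}[Switch inequality]\label{lem:switch}
Put $y=\one_u-\one_{u'}$ and $y'=\one_v-\one_{v'}$. The switch multiplies $\det_HM$ by
\[
 \Delta(e,e')=(1+y^*Gy')^2-(y^*Gy)(y'^*Gy').
\]
If $\Delta(e,e')>0$, the new matrix is positive definite on $H$. If $\Delta(e,e')\le1+1/n$, then
\begin{equation}\label{eq:raw}
 1+y^*Gy'\le\sqrt{1+\tfrac14(y^*Gy+y'^*Gy')^2}+\frac1n,
\end{equation}
or equivalently
\begin{equation}\label{eq:switch}
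 s_e+s_{e'}+(F_e-\alpha F'_e)(u')+(F_e-\alpha F'_e)(v')
 \ge-Q\bigl(z_e+z_{e'}-F'_e(u')-F'_e(v')\bigr)-\frac1n .
\end{equation}
\end{lemma}
\begin{proof}
The switch adds $yy'^*+y'y^*$ to $M$, and $y,y'\in H$. After conjugation by $G^{1/2}$, the new matrix has eigenvalues
$1+y^*Gy'\pm\sqrt{(y^*Gy)(y'^*Gy')}$ on $H$, and its other eigenvalues equal one. The larger of the two is at least one by Cauchy--Schwarz. This proves the first two assertions. The arithmetic--geometric mean inequality gives~\eqref{eq:raw}. To obtain~\eqref{eq:switch}, substitute
\begin{align*}
 y^*Gy'&=2h+\alpha(z_e+z_{e'})-s_e-s_{e'}-F_e(u')-F_e(v'),\\
 \tfrac12(y^*Gy+y'^*Gy')&=2g+z_e+z_{e'}-F'_e(u')-F'_e(v').\qedhere
\end{align*}
\end{proof}

\subsection{Truncated tree kernels}
Let $N_k$ be the matrix that counts nonbacktracking walks of length $k$. The next kernel is the Dirichlet Green function of a ball in the tree, projected to the graph. Radial test functions of this kind go back to~\cite{Nilli,Fr93}.

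\begin{lemma}[Tree kernel]\label{lem:kernel}
For an integer $R\ge2$ and $0\le a\le1$, put
\[
 \xi(k)=\frac{\theta^k\sinh((R-k)a)}{\rho\cosh a\,\sinh(Ra)-d\theta\sinh((R-1)a)},
 \qquad X=\sum_{k=0}^{R-1}\xi(k)N_k,
\]
taking the limit when $a=0$. Then
\begin{equation}\label{eq:kernel}
 (\rho\cosh a-A)X=I-\xi(R-1)N_R .
\end{equation}
Moreover, for $0\le k<R$,
\begin{equation}\label{eq:xi}
 \xi(0)\ge g-\gamma(a+1/R)-O(a^2),\qquad
 0<\theta^ke^{-ka}(1-k/R)\,\xi(0)\le\xi(k)\le g\theta^k .
\end{equation}
\end{lemma}
\begin{proof}
We have $AN_0=N_1$, $AN_1=N_2+dI$, and $AN_k=N_{k+1}+qN_{k-1}$ for $k\ge2$. The coefficients satisfy $\rho\cosh a\,\xi(0)-d\xi(1)=1$ and $\rho\cosh a\,\xi(k)=\xi(k-1)+q\xi(k+1)$, with $\xi(R)=0$. This gives~\eqref{eq:kernel}. By concavity of $x\mapsto1-e^{-2ax}$, the ratio $\sinh((R-k)a)/\sinh(Ra)$ lies between $e^{-ka}(1-k/R)$ and $1$. The case $k=1$ gives
$1/g\le1/\xi(0)\le1/g+d\theta(a+1/R)+O(a^2)$, and~\eqref{eq:xi} follows.
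\end{proof}

\section{The main proof}\label{sec:proof}
We first define the potential and its stable states. We then compare a stable state with the tree, estimate its averages, and pass from averages to individual vertices. A moment bound completes the argument.

\subsection{The potential and its stable states}
We may assume $\delta<1/10$. Set
\[
 \eps=2n^{-2/5-\delta},\quad Y=\sqrt{\eps/\log n},\quad K=n^{1/10},\quad \tau=n^{-1/20},\quad
 R_0=\lfloor\tfrac12\log_qn\rfloor,\quad \eta=40/R_0,
\]
and round the first four parameters up to powers of two. Note that $1/n=o(Y^2)$. Let $\chi$ be the convex function with
\[
 \chi(0)=0,\qquad \chi'(t)=Y\max\{-1,\min\{1,t/(2\eps)\}\}.
\]

A \emph{state} consists of a graph $A$, a number $t\ge-\tau$, a vector $f$ with $\av f=0$, and a vector $\pi\ge0$, such that
\[
 M=\rho I+\diag(w)-A,\qquad w=t+f+\pi,
\]
is positive definite on $H$. Its nontrivial eigenvalues therefore satisfy $|\lambda|<\rho+\max w$. Its potential is
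\begin{equation}\label{eq:potential}
 \Phi=\log{\det}_HM-g\sum_vw_v-\frac K2\sum_vf_v^2-\eta\sum_v\pi_v+n\chi(t).
\end{equation}
The number $-t$ is the intended margin. The vector $f$ lets us vary the diagonal on a subset of the vertices. The vector $\pi$ caps the diagonal of $G$, and will turn out to be negligible.

The trace of $M$ on $H$ is $(n-2)(\rho+\av w)$. Hence
\begin{equation}\label{eq:upper}
 \Phi\le(n-2)\log(\rho+\av w)-gn\av w-\frac K2\sum_vf_v^2+nY|t|\le Cn,
\end{equation}
where we used $-\tau\le t\le\av w$. On any set of states with $\Phi\ge-Cn$, this also bounds $\av w$ and $\av{f^2}$ by constants.

For the initial state, take Cohen's graph and $f=\pi=0$. Choose $t\in\{1,1/2,\dots,1/n\}$ to maximize $\Phi$ up to additive error one, and call the value $\Phi_0$. For fixed $t>0$, convergence of the spectral moments gives $\Phi/n\to T(\rho+t)-gt$. Thus
\begin{equation}\label{eq:start}
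 \Phi_0\ge nT(\rho)-o(n).
\end{equation}

A state is \emph{stable} if $\Phi\ge\Phi_0$ and the following conditions hold.
\begin{enumerate}
\item[(S1)] For all $v$, $z_v\le\eta+1/n$. If $\pi_v>1/n$, then also $z_v\ge\eta-1/n$.
\item[(S2)] For all $v$, $|z_v-\bar z-Kf_v|\le1/n$.
\item[(S3)] $\bar z+\chi'(t)\le1/n$. If $t>-\tau+1/n$, then also $\bar z+\chi'(t)\ge-1/n$.
\item[(S4)] For all edges $e,e'$, $\Delta(e,e')\le1+1/n$.
\item[(S5)] If $|t|\le\eps$, then for all $y\in\R^V$,
\[
 \frac{nY}{2\eps}\av y^2\le\sum_{u,v}G_{uv}^2y_uy_v+(K+1)\sum_vy_v^2 .
\]
\end{enumerate}
Conditions (S1)--(S3) are approximate first-order conditions in $\pi$, $f$ and $t$. Condition (S5) is an approximate second-order condition in $(t,f)$.

\begin{center}
\fbox{\begin{minipage}{0.92\linewidth}
\begin{algorithm}[Determinant ascent]\label{alg}
\leavevmode
\begin{enumerate}
\item Form the initial state.
\item While one of (S1)--(S5) fails, make the corresponding move of Proposition~\ref{prop:progress}. This is a switch or a small change of $(t,f,\pi)$.
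\item Return the graph.
\end{enumerate}
\end{algorithm}
\end{minipage}}
\end{center}

\begin{theorem}[Stable states]\label{thm:stable}
For large $n$, every stable state has $\max w\le-\eps/2$. The girth of its graph tends to infinity with $n$.
\end{theorem}

For the rest of this section, the state is stable and $n$ is large. Since $G$ is positive semidefinite, (S1) bounds all its entries by $g+2\eta$. Then (S2) gives $\|f\|_\infty\lesssim1/K$. Since $A$ preserves $H$, we have $MG=\Pi+(I-\Pi)\diag(w)G$. Therefore
\begin{equation}\label{eq:resolvent}
 |(MG-I)_{uv}|\le\frac2n+\frac2n\sum_x|w_x|\,|G_{xv}| .
\end{equation}

\subsection{Comparison with the tree}

\begin{lemma}[Local comparison]\label{lem:compare}
Suppose $\|w\|_\infty=O(1)$. Let $X$ be the kernel of Lemma~\ref{lem:kernel}, with $R\le R_0$. If $\rho+w\le\rho\cosh a$ within distance $R$ of $v$, then
\[
 G_{vv}\ge X_{vv}-O(n^{-1/2}),\qquad
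 |G_{uv}-X_{uv}|\lesssim(a+1/R)^{1/2}\quad\text{for all }u .
\]
\end{lemma}
\begin{proof}
Let $x=X\one_v\ge0$. By~\eqref{eq:kernel}, $Mx\le\one_v$, so $x^*Mx\le X_{vv}$. By~\eqref{eq:xi}, $\|x\|_1\lesssim q^{R/2}\le n^{1/4}$. Hence $\|x-\Pi x\|_\infty\lesssim n^{-3/4}$, and replacing $x$ by $\Pi x$ changes $x^*Mx$ by $O(n^{-1/2})$. The vector $y=G\one_v-\Pi x$ lies in $H$, so
\[
 0\le y^*My=G_{vv}-2(\Pi x)_v+(\Pi x)^*M\,\Pi x\le G_{vv}-X_{vv}+O(n^{-1/2}).
\]
This is the first claim. The right side is $O(a+1/R)$ by (S1) and~\eqref{eq:xi}. Cauchy--Schwarz gives
$|y_u|=|(G\one_u)^*My|\le(G_{uu}\,y^*My)^{1/2}$, which proves the second.
\end{proof}

\begin{lemma}[Coarse structure]\label{lem:coarse}
We have $\|w\|_\infty=o(1)$ and $\|z\|_\infty=o(1)$, and the girth tends to infinity. Moreover:
\begin{enumerate}
\item[(i)] for every $\kappa>0$ there is $r$ such that, for large $n$, $|G_{uv}|\le\kappa$ whenever $\dist(u,v)\ge r$;
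\item[(ii)] for every fixed $r$ and large $n$, $G_{uv}>0$ whenever $\dist(u,v)\le r$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The average of $w$.} Put $D=\rho I+\diag(w)$ and $\bar D=\rho+\av w$. We know that $w\ge-o(1)$ and, from~\eqref{eq:upper}, that $\bar D$ is bounded. Let $\nu_1,\dots,\nu_{n-2}<1$ be the eigenvalues of $\tilde A=D^{-1/2}AD^{-1/2}$ compressed to $D^{1/2}H$. Then
\[
 {\det}_HM={\det}_HD\,\prod_i(1-\nu_i),\qquad {\det}_HD\le\bar D^{\,n-2}.
\]
For fixed $k$, Cauchy interlacing gives $\sum_i\nu_i^k=\tr\tilde A^k+o(n)$. Exactly $nW_k$ closed walks of length $k$ lift to closed walks in the tree. This set is invariant under cyclic shifts, so each position of a uniformly chosen member is a uniform vertex. Jensen's inequality now gives $\tr\tilde A^k\ge nW_k\bar D^{-k}$.

For $\nu<1$ we have $\log(1-\nu)\le-\sum_{k=1}^{2j-1}\nu^k/k$. Thus, for every fixed $j$,
\[
 \frac\Phi n\le\log\bar D-\sum_{k=1}^{2j-1}\frac{W_k}{k\bar D^k}-g(\bar D-\rho)+o(1).
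\]
By~\eqref{eq:start}, any limit point $x\ge\rho$ of $\bar D$ satisfies $T(x)-g(x-\rho)\ge T(\rho)$. Since $T'<g$ on $(\rho,\infty)$, this forces $x=\rho$. Hence $\av w=o(1)$. It follows that $\av{|w|}=o(1)$ and $t=o(1)$.

\emph{The maximum of $w$.} If $\pi_u\le1/n$, then $w_u=o(1)$. Otherwise $G_{uu}=g+o(1)$ by (S1), and~\eqref{eq:resolvent} gives
\begin{equation}\label{eq:saturated}
 (\rho+w_u)(g+o(1))=1+(AG)_{uu}+o(1).
\end{equation}
In particular $\|w\|_\infty=O(1)$.

Fix $R$ and put $a=1/R$. Since $\av{|w|}=o(1)$, Lemma~\ref{lem:compare} applies at all but $o(n)$ vertices. Given any edge $e=uv$, choose an edge $e'=u'v'$ at distance greater than $R$ from it such that the lemma applies at $u'$ and $v'$. The four entries of $G$ between $e$ and $e'$ are $O(R^{-1/2})$, and $G_{u'v'}\ge h-O(R^{-1/2})$. By~\eqref{eq:raw} and (S1),
\[
 1+G_{uv}+h\le\sqrt{1+4g^2}+O(R^{-1/2}).
\]
As $R$ is arbitrary, $G_{uv}\le h+o(1)$ on every edge. Since $\rho g=1+dh$, equation~\eqref{eq:saturated} gives $w_u\le o(1)$.

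\emph{Consequences.} Lemma~\ref{lem:compare} now applies at every vertex, for every fixed $R$ and $a=1/R$. Its first inequality and (S1) give $\|z\|_\infty=o(1)$. A cycle of fixed length $k\ge2$ through $v$ would give $X_{vv}\ge\xi(0)+\xi(k)$, and then $z_v\ge g\theta^k-o(1)$. So the girth tends to infinity. Assertion (i) holds because $X_{uv}=0$ when $\dist(u,v)\ge R$. Assertion (ii) follows from $X_{uv}\ge\xi(\dist(u,v))$ on taking $R$ large in terms of $r$.
\end{proof}

\subsection{Almost nonnegative rows}
The remaining errors are measured by
\[
 B=\av{|s|}+\av{z^2}+\av{|w|}+Y^2 .
\]
A ball of fixed radius has bounded size. Lemma~\ref{lem:coarse}(i) therefore shows that every function $0\le\varphi\le C$ satisfies
\begin{equation}\label{eq:gain}
 \frac1n\sum_x\varphi(x)|G_{xv}|=o\bigl(\av\varphi+Y^2\bigr).
\end{equation}
By~\eqref{eq:resolvent}, every entry of $MG-I$ is then $o(B)$. On the diagonal, using $\rho g=1+dh$, this reads
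\begin{equation}\label{eq:vertex}
 w_uG_{uu}+\frac\rho2(z-Pz)_u+\sum_{e\ni u}s_e=o(B).
\end{equation}

For an edge $e=uv$, put
\[
 \beta_e=s_e^++z_e^2,\qquad \varphi_e(x)=G_{ux}+G_{vx},\qquad m_e(x)=|G_{ux}|+|G_{vx}| .
\]
Also put $b_0(x)=\sum_{e\ni x}\beta_e+|w_x|+B$ and $b=b_0+Pb_0$. Then $b\ge B$ and $\av b\lesssim B$. The next lemma says that $\varphi_e$ almost dominates $m_e$.

\begin{lemma}[Row inequalities]\label{lem:rows}
For every fixed $\kappa>0$ and large $n$, every edge $e$ satisfies
\begin{equation}\label{eq:rows}
 (\rho-A)\varphi_e\ge-Cb,\qquad
 m_e\le\varphi_e+C(\beta_e+b)+\kappa(I+P)^2m_e .
\end{equation}
Moreover, $\av{m_e^2}=o(\beta_e+B)$.
\end{lemma}
\begin{proof}
Write $F=F_e$ and $F'=F'_e$. The bound on $MG-I$ gives
$(AG)_{xy}=\rho G_{xy}-I_{xy}+O(b_0(x))$. This proves the first inequality in~\eqref{eq:rows}, and also
\begin{equation}\label{eq:FF}
 PF\le\alpha F'+Cb_0,\qquad |PF'-\alpha F|\le Cb_0 .
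\end{equation}
Average~\eqref{eq:switch} over the $d$ edges $e'$ at a vertex $x$. The terms linear in $F,F'$ become the value at $x$ of
\[
 F-\alpha F'+PF-\alpha PF'\le(1-\alpha^2)F+Cb_0 .
\]
Since $Q(y)\le y^2/2$ and $\alpha<1$, we obtain
\[
 F\ge-C\bigl(\beta_e+b_0+(I+P)F'^2\bigr).
\]

Fix $\kappa'>0$. If $F(x)<0$, then $x$ is far from $e$ by Lemma~\ref{lem:coarse}(ii). Part (i) of that lemma then gives $|F'|\le\kappa'$ at $x$ and its neighbors. Hence
\[
 F^-\le C(\beta_e+b_0)+C\kappa'(I+P)m_e .
\]
By~\eqref{eq:FF}, $(F')^-\le\alpha^{-1}PF^-+Cb_0$. Since $m_e=\varphi_e+2F^-+2(F')^-$, a small choice of $\kappa'$ proves the second inequality in~\eqref{eq:rows}.

Average that inequality over $V$ with $\kappa=1/8$. As $\av{\varphi_e}=0$, we get $\av{m_e}\lesssim\beta_e+B$. The last assertion now follows from~\eqref{eq:gain}.
\end{proof}

We can now bound $B$ in terms of the two scalars $t$ and $\bar z$. Put
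\[
 \sigma=|t|+\bar z^2+Y^2 .
\]
The nontrivial eigenvalues of $P$ are at most $\alpha+o(1)$. Thus the lazy walk $L=(I+P)/2$ has a constant spectral gap, and there is $\ell=O(\log n)$ with
\begin{equation}\label{eq:mix}
 \|L^\ell\varphi-\av\varphi\|_\infty\le\|\varphi\|_\infty/n\qquad\text{for all }\varphi .
\end{equation}

\begin{lemma}[Averages]\label{lem:averages}
We have $B\lesssim\sigma$ and $t\le\eps$. Moreover,
\begin{equation}\label{eq:fluct}
 \Var z=o(\sigma),\qquad \av{|z-\bar z|}\lesssim\sigma\log n,
\end{equation}
and every edge satisfies
\begin{equation}\label{eq:slack}
 s_e^-\le(c_0+o(1))(z_e+\bar z)^2+C|t|+o(\sigma).
\end{equation}
\end{lemma}
\begin{proof}
Equation~\eqref{eq:vertex} gives $\av{|z-Pz|}\lesssim B$. By the spectral gap and $\|z\|_\infty=o(1)$,
\[
 \Var z\lesssim\av{(z-\bar z)(z-Pz)}=o(B).
\]
Telescoping $z-L^\ell z$ and using~\eqref{eq:mix} gives $\av{|z-\bar z|}\lesssim B\log n$. Then (S2) gives $\av{|f|}=o(B)$.

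Fix $e$ and average~\eqref{eq:switch} over all edges $e'$. The terms linear in $F_e,F'_e$ vanish. The argument of $Q$ has mean $z_e+\bar z$, and its variance is
$O(\Var z+\av{m_e^2})=o(\beta_e+B)$. Since $Q''\le1$,
\begin{equation}\label{eq:averaged}
 s_e+\av s\ge-Q(z_e+\bar z)-o(\beta_e+B).
\end{equation}
Averaging over $e$ gives $\av s\ge-C\bar z^2-o(B)$. The average of~\eqref{eq:vertex} is
$g(t+\av\pi)+d\av s=o(B)$. Since $\pi\ge0$, these two relations imply
\begin{equation}\label{eq:means}
 \av s\le C|t|+o(B),\qquad t+\av\pi\le C\bar z^2+o(B).
\end{equation}

If $s_e<0$, then $\beta_e=z_e^2\le2(z_e+\bar z)^2+2B$. So~\eqref{eq:averaged} and~\eqref{eq:means} prove~\eqref{eq:slack} with $o(B)$ in place of $o(\sigma)$. Each of the quantities
\[
 \av{|s|}=\av s+2\av{s^-},\qquad \av{z^2}=\bar z^2+\Var z,\qquad
 \av{|w|}\le|t|+\av{|f|}+\av\pi
\]
is therefore at most $C\sigma+o(B)$. Hence $B\lesssim\sigma$, which proves~\eqref{eq:fluct} and~\eqref{eq:slack}.

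Finally, suppose $t>0$. Then $|\bar z|\le2Y$ by (S3), and~\eqref{eq:means} gives $t\le CY^2+o(t)$. Thus $t=o(\eps)$.
\end{proof}

\subsection{From the average to every vertex}
An eigenvalue bound requires $w_v<0$ at every vertex. We deduce this from a negative value of $t$.

\begin{lemma}[Uniform margin]\label{lem:uniform}
If $t<-\eps$, then $\max w\le t/2$.
\end{lemma}
\begin{proof}
Note that $|t|\le\tau$, and that $\bar z\le2Y$ by (S3). Insert~\eqref{eq:slack} into~\eqref{eq:vertex}. For some $c_1=c_0+o(1)$ and every $u$,
\begin{equation}\label{eq:sub}
 w_uG_{uu}+\frac\rho2z_u\le
 \sum_{v\sim u}\Bigl[\frac\alpha2z_v+c_1\Bigl(\frac{z_u+z_v}2+\bar z\Bigr)^2\Bigr]+C|t|+o(\sigma).
\end{equation}
The bracket is increasing in $z_v$ while its arguments are $o(1)$. We may thus replace each $z_v$ by a larger number of size $o(1)$.

\emph{Step 1: $|\bar z|\le\eta/2$.} Suppose instead that $\zeta=-\bar z>\eta/2$. Then $\sigma\lesssim\zeta^2$, while $|t|$ and $1/K$ are $o(\zeta^2)$. If $\pi_u\le1/n$, we have $w_u=o(\zeta^2)$. Otherwise $z_u=\eta+O(1/n)$. Replacing each $z_v$ by $\eta+1/n$ in~\eqref{eq:sub} gives
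\[
 w_u(g+o(1))\le dc_1(\eta-\zeta)^2+o(\zeta^2)\le(dc_0+o(1))\zeta^2 .
\]
Since $2dc_0/(g\rho)=1/(2\gamma^2)$, it follows that $\rho+w\le\rho\cosh a$ everywhere, for some $a$ with $\gamma a=(2^{-1/2}+o(1))\zeta$. Apply Lemma~\ref{lem:compare} with $R=R_0$. By~\eqref{eq:xi}, every vertex satisfies
\[
 -z_v\le(2^{-1/2}+o(1))\zeta+\gamma/R_0 .
\]
But $\gamma/R_0\le3\sqrt2\,\eta/40<0.22\,\zeta$. Averaging over $v$ gives $\zeta\le0.95\,\zeta$, a contradiction.

\emph{Step 2: the cap is not reached.} Let $\psi=(z-|\bar z|)^+\le2\eta$. If $\psi_u>0$, then $z_u>\bar z$, so $w_u\ge t-1/n$ by (S2). At such a vertex, replace each $z_v$ by $|\bar z|+\psi_v$ in~\eqref{eq:sub}. Since $0\le|\bar z|+\bar z\le4Y$ and $\psi^2\le2\eta\psi$, we obtain
\[
 \psi\le(1+C\eta)P\psi+E,\qquad E=C(|t|+Y^2)+o(\sigma).
\]
This is trivially true where $\psi=0$, and it remains true with $L$ in place of $P$. Iterate it $\ell$ times. As $\eta\ell=O(1)$ and $\av\psi\le\av{|z-\bar z|}$, the bound~\eqref{eq:mix} gives
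\begin{equation}\label{eq:max}
 \max z\le|\bar z|+C\av{|z-\bar z|}+CE\log n .
\end{equation}
By Step 1, $\sigma\lesssim\eta^2$. Hence $E\log n=o(\eta)$ and $\av{|z-\bar z|}\le\sqrt{\Var z}=o(\eta)$. Thus $\max z\le\eta/2+o(\eta)$, and (S1) forces $\pi\le1/n$ everywhere.

\emph{Step 3: the bound on $w$.} If $t\le-\tau+1/n$, then $\max w\le t+O(1/K)\le t/2$. Otherwise (S3) and $t<-\eps$ give $0\le\bar z\le2Y$, so $\sigma\lesssim|t|$. By~\eqref{eq:fluct} and~\eqref{eq:max}, $\max z-\bar z\lesssim|t|\log n$. Then (S2) gives $\max f\lesssim|t|(\log n)/K$, and again $\max w\le t/2$.
\end{proof}

\subsection{The moment bound and completion of the proof}
It remains to exclude $|t|\le\eps$. The operator $N_r$ multiplies an eigenfunction of eigenvalue $\rho$ by about $rq^{r/2}$. It multiplies the $L^p$ norm of any nonnegative function by at least $q^{r/p}$, which is larger when $p<2$. A function that nearly has both properties must be as small as its error terms. Our errors are controlled only on average, so we use a weight built by the iteration of Rubio de Francia~\cite{RdF}.

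\begin{lemma}[Moment bound]\label{lem:moment}
Fix $1<p<2$, and allow constants to depend on $p$. There is $U\subseteq V$ with $|U|\ge n/2$ such that
\[
 \sum_{u,x\in U}G_{ux}^2\lesssim n^2B^p .
\]
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:kernel} with $a=0$ and $R=r$, and put
\[
 \Lambda=1/\xi(r-1)=(r/g+d\theta)\,q^{(r-1)/2}.
\]
Fix $r$ so large that $(q^r/3)^{1/p}\ge\Lambda+2$. The matrix $S=N_r/(dq^{r-1})$ is symmetric and stochastic. Define
\[
 \mu=\sum_{k\ge0}3^{-k}(P+S)^kb,\qquad U=\{x:\mu(x)\le2\av\mu\},\qquad
 \|\varphi\|=\av{|\varphi|^p\mu^{1-p}}^{1/p}.
\]
Then $\mu\ge b\ge B$, $(P+S)\mu\le3\mu$, and $\av\mu=3\av b\lesssim B$. Markov's inequality gives $|U|\ge n/2$. The values of $\mu$ at adjacent vertices differ by a factor at most $3d$. Hence $P$ and $N_r$ have bounded operator norms for $\|\cdot\|$, and $X\mu+N_r\mu\lesssim\mu$.

Fix $u\in U$ and an edge $e$ at $u$. Write $m=m_e$ and $\varphi=\varphi_e$. We have $\beta_e\le\mu(u)\lesssim B$, so $\beta_e\lesssim\mu$ everywhere. By~\eqref{eq:kernel} and the first inequality in~\eqref{eq:rows},
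\[
 N_r\varphi=\Lambda\bigl(\varphi-X(\rho-A)\varphi\bigr)\le\Lambda m+C\mu .
\]
Apply $N_r$ to the second inequality in~\eqref{eq:rows}, with $\kappa$ so small that $\kappa N_r(I+P)^2$ has norm at most one. This gives
\begin{equation}\label{eq:Nupper}
 \|N_rm\|\le(\Lambda+1)\|m\|+C\|\mu\| .
\end{equation}

The entries of $N_r$ are nonnegative integers, so $(N_rm)^p\ge N_r(m^p)$. Jensen's inequality gives $S(\mu^{1-p})\ge(S\mu)^{1-p}\ge\mu^{1-p}/3$. By symmetry of $N_r$,
\[
 \|N_rm\|^p\ge\av{m^pN_r(\mu^{1-p})}\ge\frac{q^r}3\|m\|^p\ge(\Lambda+2)^p\|m\|^p .
\]
Together with~\eqref{eq:Nupper}, this yields $\|m\|^p\lesssim\|\mu\|^p=\av\mu\lesssim B$. On $U$ we have $\mu\lesssim B$, so $\sum_{x\in U}m(x)^p\lesssim nB^p$. The entries of $G$ are bounded, so $G_{ux}^2\lesssim m(x)^p$. Summing over $u\in U$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The girth assertion is in Lemma~\ref{lem:coarse}. Suppose $|t|\le\eps$. Then $|\bar z|\le2Y$ by (S3), and Lemma~\ref{lem:averages} gives $B\lesssim\eps$. Choose $1<p<2$ with $(2/5+\delta)(p+1/2)>1$. Apply (S5) to the indicator of the set $U$ in Lemma~\ref{lem:moment}:
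\[
 \frac{nY}{8\eps}\le Cn^2\eps^p+(K+1)n .
\]
Here $Y/\eps\gtrsim(\eps\log n)^{-1/2}$, which is much larger than $K$. Therefore
\[
 1\lesssim n\,\eps^{p+1/2}\sqrt{\log n}.
\]
The right side tends to zero by the choice of $p$, a contradiction. Since $t\le\eps$ by Lemma~\ref{lem:averages}, we must have $t<-\eps$. Lemma~\ref{lem:uniform} gives $\max w\le-\eps/2$.
\end{proof}

\section{Computational complexity}\label{sec:complexity}
We now show that stable states exist and that Algorithm~\ref{alg} reaches one.

\begin{proposition}[Progress]\label{prop:progress}
Every unstable state with $\Phi\ge\Phi_0$ admits a move that increases $\Phi$ by at least $n^{-C}$. With these moves, Algorithm~\ref{alg} stops after polynomially many bit operations.
\end{proposition}
\begin{proof}
First suppose $z_v>\eta+1/n$ for some $v$. Increase $\pi_v$ by $n^{-2}$. The potential changes by
\[
 \log(1+n^{-2}G_{vv})-(g+\eta)n^{-2}\ge n^{-3}-O(n^{-4}).
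\]
We make other moves only when there is no such vertex, so that $\|G\|\le\tr G=O(n)$. If (S4) fails, perform the offending switch. By Lemma~\ref{lem:switch}, the result is a state and $\Phi$ increases by at least $\log(1+1/n)$.

For the remaining cases, note that $M$ stays positive definite on $H$, with inverse of norm $O(n)$, when each $w_v$ changes by $O(n^{-2})$. In this neighborhood the first three derivatives of $\log\det_HM$ are polynomially bounded. So is the Lipschitz constant of $\nabla\Phi$.

The derivatives of $\Phi$ in $\pi_v$, in $f$ along $\one_v-1/n$, and in $t$ are, respectively,
\[
 z_v-\eta,\qquad z_v-\bar z-Kf_v,\qquad n(\bar z+\chi'(t)).
\]
A failure of (S1), (S2) or (S3) thus gives a direction of slope at least $1/n$, along which the constraints on $\pi$ and $t$ allow a step of length $1/n$. A sufficiently small inverse-polynomial step gains $n^{-C}$.

If (S5) fails, let $y$ be a violating unit vector. Move $t$ at rate $\av y$ and $f$ at rate $y-\av y$. Since $|t|\le\eps$, the function $\chi$ is quadratic within distance $\eps$ of $t$. The second derivative of $\Phi$ along this line is
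\[
 -\sum_{u,v}G_{uv}^2y_uy_v-K\sum_v(y_v-\av y)^2+\frac{nY}{2\eps}\av y^2>1 .
\]
Choose the sign of $y$ so that the slope is nonnegative. An inverse-polynomial step again gains $n^{-C}$.

By~\eqref{eq:upper} and~\eqref{eq:start}, the total increase is $O(n)$ and the variables stay polynomially bounded. In particular there are polynomially many moves. Keep $t,f,\pi$ on a fixed rational grid of inverse-polynomial mesh that contains $n^{-2}$ and the initial value of $t$. After a gradient or curvature step, round to this grid, rounding $t,\pi$ upward and preserving $\av f=0$. For a fine enough mesh this loses less than half the gain. All tests then involve matrices over $\mathbb Q(\sqrt q)$ with entries of polynomial bit length. Gaussian elimination computes $G$, decides (S5), and finds a violating vector if there is one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:progress}, Algorithm~\ref{alg} reaches a stable state in polynomial time. By Theorem~\ref{thm:stable}, its nontrivial eigenvalues satisfy
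$|\lambda|<\rho-\eps/2\le2\sqrt{d-1}-n^{-2/5-\delta}$.
In particular the graph is connected. Its girth tends to infinity, so it is simple for large $n$.
\end{proof}

\section{Discussion and conclusion}
For fixed $d$, the largest margin on $n$ vertices now lies between $n^{-2/5-o(1)}$ and $O(1/\log^2n)$. The Tracy--Widom scale describes typical graphs but not extremal ones. The exact order remains open.

The exponent $2/5$ comes from balancing $\eps^2$ against $1/(n\sqrt\eps)$. The loss of $\delta$ enters through the restriction $p<2$ in Lemma~\ref{lem:moment}. A heuristic, which we have not proved, suggests that the true exponent may be $1/3$. Emptying an edge interval of length $\eps$ displaces about $k=n\eps^{3/2}$ eigenvalues. Under random-matrix statistics this has probability $e^{-\Theta(k^2)}$, while there are $e^{\Theta(n\log n)}$ regular graphs.

The proof has two further limitations. It keeps $d$ fixed and gives no explicit threshold for $n$, whereas the bound of~\cite{CM} holds for all degrees and all even sizes. It also uses bipartite symmetry to control the bottom of the spectrum. For nonbipartite graphs one would multiply two determinants, as in~\cite{JSS}. A switch then constrains only the sum of two slacks, and we do not know how to obtain the margin at both ends.

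\end{document}
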